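\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand\bA{{\mathbb A}}
\newcommand\bE{{\mathbb E}}
\newcommand\bF{{\mathbb F}}
\newcommand\bG{{\mathbb G}}
\newcommand\bO{{\mathbb O}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cO{{\mathcal O}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\cW{{\mathcal W}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\depth{\operatorname{depth}}
\newcommand\End{\operatorname{End}}
\newcommand\Fr{\operatorname{Fr}}
\newcommand\inv{\operatorname{inv}}
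\newcommand\Nef{\operatorname{Nef}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\vol{\operatorname{vol}}

\title[Almost homogeneous varieties over function fields]
{Counting points of almost homogeneous varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a finite field $\bF_q$, on
which a reductive group acts with an open orbit having smooth connected
isotropy groups. Assuming that these data are split, we determine the
asymptotic number of morphisms of a given class from any curve to $X$
that meet the open orbit, and we show that these morphisms are
equidistributed. This proves the conjecture of Manin and Peyre for $X$
over every global function field with constant field $\bF_q$. There is no
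condition on $q$, on the complexity of the action or on the boundary, and
the isotropy groups need not be reductive.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}
\label{sec:intro}

Let $X$ be a smooth projective variety of positive dimension over a
finite field $k=\bF_q$, and let $C$ be a smooth projective curve over $k$
with function field $F$. The $F$-rational points of $X$ are the morphisms
$\phi:C\to X$. Each of them has a class $\beta$ in the dual of $\Pic(X)$,
defined by $L\cdot\beta=\deg\phi^*L$. When $X$ is close to being Fano,
Batyrev, Manin and Peyre predict that the number of morphisms of class
$\beta$ grows like $q^{-K_X\cdot\beta}$ (see \cite{FMT89,Pe12,Pe21,LT26}).
The leading constant should be determined by the numbers of points of $X$
over the finite extensions of $k$. For a split variety of Picard rank
$r$, it is
\begin{equation}\label{eqn:const}
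c(X,C)=q^{(1-g_C)\dim X}\Big(\frac{h_C\,q^{1-g_C}}{q-1}\Big)^r
\prod_v\Big(1-\frac1{q_v}\Big)^r\,\frac{|X(k_v)|}{q_v^{\dim X}}.
\end{equation}
Here $g_C$ and $h_C$ are the genus and the class number of $C$, and $v$
runs over its closed points, with residue fields $k_v$ of order $q_v$.

For varieties homogeneous under a linear algebraic group, the numbers of
points over finite fields were described by Brion and Peyre \cite{BP10}.
We shall establish the corresponding global prediction, for the
equivariant compactifications of homogeneous varieties under reductive
groups.

We say that $X$ is \emph{split almost homogeneous} if a split connected
reductive group $G_0$ acts on $X$ with an open orbit $U\cong G_0/H_0$
such that
\begin{itemize}
\item $H_0$ is smooth and connected, and has a split maximal torus;
\item the irreducible components of codimension one of $X\setminus U$ are
geometrically irreducible.
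\end{itemize}
The splitting conditions always hold after a finite extension of $k$. Let
$\Nef(X)$ be the cone dual to the cone of effective divisors, and let
$N(\beta)$ be the number of morphisms $C\to X$ of class $\beta$ whose
image meets $U$. Our main result is the following:

\begin{theorem}\label{thm:count}
Let $X$ be a split almost homogeneous variety. Then
\[
N(\beta)\sim c(X,C)\,q^{-K_X\cdot\beta}
\]
as $\beta$ tends to infinity in any closed cone whose non-zero elements
are interior to $\Nef(X)$.
\end{theorem}

These morphisms are also equidistributed in the space of adelic points:

\begin{theorem}\label{thm:equi}
In the situation of Theorem \ref{thm:count}, let $N$ be a finite
subscheme of $C$. Among the morphisms counted by $N(\beta)$, the
proportion of those having a prescribed restriction to $N$ tends to
$1/|X(N)|$.
\end{theorem}

Summing over all classes, we obtain Manin's conjecture with Peyre's
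constant. The exceptional set is just the boundary.

\begin{theorem}\label{thm:manin}
Let $X$ be a split almost homogeneous variety. Then $-K_X$ is big. Let
$a$ be the largest integer dividing it in $\Pic(X)$, and put
$\alpha(X)=r\vol\{\beta\in\Nef(X):-K_X\cdot\beta\le1\}$. As $d$ tends to
infinity through multiples of $a$, the number of points of $U(F)$ of
anticanonical height $q^d$ is asymptotic to
\[
a\,\alpha(X)\,c(X,C)\,d^{\,r-1}q^d .
\]
\end{theorem}

Over function fields, the conjecture was known for flag varieties
\cite{Pe12} and toric varieties \cite{Bo11}, which are special cases of
the above when split. It is also known for certain compactifications of
forms of vector groups \cite{Al25}. For recent results on del Pezzo
surfaces, see \cite{DLTT25,BFG26}; the homological method of
\cite{DLTT25} requires $q$ to be large. Our theorems cover all split
smooth projective spherical varieties with smooth connected generic
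isotropy group, such as the wonderful compactifications of adjoint
groups. They also cover actions of any complexity, for instance the
compactifications of $G_0$ to which only the left action extends. For
these, the effective cone need not be generated by boundary divisors.

The closest earlier work is that of Takloo-Bighash, Tanimoto and
Tschinkel \cite{TTT26}, over number fields. They treat compactifications
of solvable groups, of semisimple groups, and of spaces $G_0/H_0$ where
$H_0$ is reductive and its derived group is spherical. For semisimple
groups, their proof uses a height inequality of Vojta's type. As far as
we know, arbitrary connected isotropy groups had not been treated over
any global field.

The proof starts from a mean value formula on the universal torsor, in
the style of \cite{BR95} (Section \ref{sec:mean}). It remains to show
that a certain random $G$-bundle on $C$ is equidistributed. In Section
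\ref{sec:modif}, we show that its law is almost unchanged by Hecke
modifications built from a very free rational curve. In Section
\ref{sec:cusp}, we show that the bundle is almost semistable. The tool
here is Stepanov's polynomial method, combined with the Frobenius
invariance of a Harder--Narasimhan filtration. In Section \ref{sec:conc},
we show that a random point satisfies no differential equation of
subexponential degree. The determinant method then applies on jet
schemes, and we conclude in Section \ref{sec:proofs}.

The broad outline (a bound in the cusp, polynomial interpolation, and
Hecke operators attached to the boundary) is shared with the semisimple
case of \cite{TTT26}. The use of adelic mixing for such problems goes
back to \cite{GMO08}. Our last step is inspired by Tao's entropy argument
\cite{Ta16}.

\medskip
\noindent
{\bf Notation and conventions.} Varieties are geometrically integral. We
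write $F_v$, $\cO_v$, $\bA$ and $\bO=\prod_v\cO_v$ for the completions,
their rings of integers, the adeles and the integral adeles. Affine space
is $\mathbf A^n$. The symbol $J^lV$ denotes the scheme of $l$-jets of a
variety $V$; it is an algebraic group if $V$ is. The degree of a locally
closed subset of affine space is the sum of the degrees of its
irreducible components. Implied constants may depend on $X$, on $C$, and
on any data that have been declared fixed. We use the Lang--Weil
estimates and the Schwartz--Zippel bound freely.

\section{A mean value formula}
\label{sec:mean}

Since $G_0$ is rational and $G_0\to U$ is smooth, $X$ is separably
rationally connected. Thus $X_{\bar k}$ is simply connected and has no
non-zero regular $1$-form (see \cite{De03}), so its Picard group is
torsion-free. By the splitting conditions, this group equals $\Pic(X)$.

Let $T$ be the split torus with character group $\Pic(X)$, and let
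$Y\to X$ be the universal $T$-torsor. Then $Y$ is quasi-affine,
$k[Y]=\bigoplus_LH^0(X,L)$, $\Pic(Y)=0$ and $k[Y]^\times=k^\times$.
Choose a central extension $G_1$ of $G_0$ by a split torus, with simply
connected derived group. Every line bundle on $X$ is $G_1$-linearizable,
so $G:=G_1\times T$ acts on $Y$. The preimage of $U$ is an orbit
$Y^\circ=Gy_0\cong G/H$, where $y_0$ is a $k$-point and $H$ is isomorphic
to the preimage of $H_0$ in $G_1$. Let $G'$ be the derived group of $G$,
let $Z$ be its radical, and put $\bar G:=G/Z$.

Let $D_i$, $i\in I$, be the divisors in $X\setminus U$. The preimage
$Y_i$ of $D_i$ has an equation $s_i\in k[Y]$ with $s_i(gy_0)=\chi_i(g)$,
where $\chi_i$ is a character of $G$. The exact sequence
\[
0\to k[Y^\circ]^\times/k^\times\to X^*(G)\to X^*(H)\to\Pic(Y^\circ)=0
\]
yields a decomposition $G/G'=S\times A$. Here $S=\bG_m^I$ has coordinates
$\chi_i$, and $A$ is the largest toric quotient of $H$. Denote the
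projection by $p_A:G\to A$. The group $H':=H\cap G'$ is smooth and
connected, and has no characters. The fibers of $s=(s_i):Y^\circ\to S$
are the $G'$-orbits.

Fix a nowhere vanishing volume form $\varpi$ on $Y$. It is semi-invariant
with a weight $\varkappa\in X^*(G)$, whose restriction to $T$ is $-K_X$.
It defines Tamagawa measures on $Y(\bO)$ and on the fibers of $s$.

\medskip

Define $\deg:G(\bA)\to X_*(G/G')$ by
$|\chi(g)|=q^{-\langle\chi,\deg g\rangle}$. Let
$\cC\subset X_*(G/G')_\bR=X_*(Z)_\bR$ be the cone dual to the set of
weights of $Z$ in $k[Y]$. The weights in $H^0(X,L)$ are $O(|L|)$, as one
sees by multiplying with a suitable eigenvector so as to land in the
(finitely generated) section ring of a fixed ample line bundle. Therefore
the interior of $\Nef(X)\subset X_*(T)_\bR$ lies in the interior of
$\cC$.

From now on, $\delta$ runs through a sequence in $X_*(G/G')$ such that
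$d:=|\delta|\to\infty$, and such that $\delta$ stays in a closed cone
whose non-zero elements are interior to $\cC$. In particular,
$d_i:=\langle\chi_i,\delta\rangle\gg d$. Our limit statements will be
proved for all such sequences. Hence they are uniform when $\delta$ is
changed by $o(d)$, and uniform in any data that may depend on $\delta$.

Put $[G]:=G(\bA)/G(F)$, and let $[G]_\delta$ be the part of degree
$\delta$. For a function $\Phi$ on $[G]$, let $\Phi'(g)$ be its mean on
the orbit $G'(\bA)g$. For a function $f$ on $Y(\bO)$, extended by zero,
put
\[
\Theta_f(g):=\sum_{y\in Y^\circ(F)}f(gy).
\]
Our aim is to estimate $\Theta_f$ on $T(\bA)$. In this section we
estimate $\Theta_f'$.

\medskip

Let $\cT_i\subset J^lX$ be the variety of jets transversal to $D_i$ at a
smooth point of $X\setminus U$. We shall use two standard facts.

\smallskip
\noindent
(A) If an arc in $X$ has contact order $\rho$ with $X\setminus U$, then
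its orbit under the arc group of $G$ contains every arc that agrees with
it to a certain order $O(\rho+1)$. This is Hensel's lemma. In particular,
for large $l$, the orbit of a transversal arc depends only on its
$l$-jet.

\smallskip
\noindent
(B) Let $\phi:\bP^1\to X$ be such that all summands of $\phi^*T_X$ have
large degree. Then the deformations of $\phi$, possibly with a prescribed
jet at $0$, form a smooth scheme near $\phi$. The evaluation of $l$-jets
at one or two other points is smooth (see \cite[II.3]{Ko96}). So, given
dense open subsets $\cT_i'\subset\cT_i$, a general deformation meets
$X\setminus U$ only at points of $\mathbf A^1$ and with jets in
$\bigcup\cT'_i$, except at $0$ if the jet there is prescribed. Indeed,
the jets to be avoided form a set of codimension at least two.

\medskip

Let $\Pi$ be the fundamental group of the split semisimple group
$H'/R_u(H)$. The twisted forms of $R_u(H)$ are split, so they affect
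neither $H^1$ nor Tamagawa numbers (see \cite{Oe84}). We use the
following known results.
\begin{itemize}
\item The groups $G$ and $G'$ have trivial $H^1$ over $F$ and over $F_v$.
We have $H^1(F_v,H)=H^1(F_v,H')=\Pi$, and $H^1(F,H')$ is the kernel of
the sum map $\bigoplus_v\Pi\to\Pi$ (see \cite{BK23}).
\item The Tamagawa number of $G'$ is $1$, and that of every inner form of
$H'$ is $|\Pi|$ (see \cite{GL19} and \cite[Thm.~1.1]{Ro21}).
\end{itemize}
Thus the $G(F_v)$-orbits in $Y^\circ(F_v)$ are the fibers of a map
$\inv_v:Y^\circ(F_v)\to\Pi$, which vanishes on $Y^\circ(\cO_v)$.

\begin{lemma}\label{lem:brauer}
Let $b$ be a non-trivial character of $\Pi$. Then there is $i\in I$ such
that the integral of $b\circ\inv_v$ over the set of $z\in Y(\cO_v)$ with
$\ord_vs_i(z)=1$ and $\ord_vs_{i'}(z)=0$ for $i'\ne i$ is
$O(q_v^{-3/2})$.
\end{lemma}

\begin{proof}
The character $b$ defines a central extension of $H$ by $\bG_m$. Hence it
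defines a Brauer class on $U$, whose local invariants are $b\circ\inv_v$.
Take $l$ as in (A). Over an affine open subset $\Spec R$ of $\cT_i$, lift
the universal jet to an arc with coefficients in the henselization of
$R[\pi]$ along $\pi=0$. For a perfect field $K$, Witt's theorem gives
$\operatorname{Br}K((\pi))=\operatorname{Br}K\oplus
H^1(K,\bQ/{\mathbb Z})$, and likewise in the henselian case. Apply this
to the perfect closure of the fraction field of $R$, and spread out. We
obtain a dense open subset $\cT_i'\subset\cT_i$ and a character $\rho_i$
of its fundamental group with the following property: for any arc $z$
over a finite field with jet $\xi\in\cT_i'$, the value $b(\inv z)$ is the
value of $\rho_i$ on the Frobenius at $\xi$. If some $\rho_i$ is
geometrically non-trivial, the assertion follows from the Chebotarev
theorem.

Otherwise, all $\rho_i$ become trivial over a finite extension of $k$,
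which we take as ground field. By the above description of $H^1$, there
is $\phi\in U(k(t))$ such that $b(\inv_0\phi)\ne1$. This property is
preserved by each of the following operations:
\begin{itemize}
\item extending $k$ by a degree prime to $|\Pi|$;
\item translating $\phi$ by an element of $G_0(k(t))$;
\item composing $\phi$ with a self-map of $\bP^1$ that fixes $0$ and is
\'etale there.
\end{itemize}
Translate $\phi$ by a general line in the big cell of $G_0$. The
evaluation of this family at two points is smooth, so $\phi$ becomes very
free. Then compose with a map of large degree, so that (B) applies with
the jet at $0$ prescribed to the order required by (A). The component of
the space of deformations through $\phi$ is geometrically irreducible. So
it has general points over all large extensions of $k$. Such a point is a
morphism for which $b\circ\inv_v$ is non-trivial at $v=0$ only. This
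contradicts reciprocity.
\end{proof}

\begin{proposition}\label{prop:mean}
For all $g\in G(\bA)$ we have
$\Theta_1'(g)\ll q^{\langle\varkappa,\deg g\rangle}$. For a fixed locally
constant function $f$, and $g$ of degree $\delta$, we have
\[
\Theta'_f(g)=q^{\langle\varkappa,\delta\rangle}
\Big(\int_{Y(\bO)}f+o(1)\Big).
\]
\end{proposition}

\begin{proof}
For $\sigma\in S(\bA)$ and a character $b$ of $\Pi$, let
$\Psi_{f,b}(\sigma)$ be the integral of $f(z)\prod_vb(\inv_vz_v)$ over
the adelic points of $s^{-1}(\sigma)$. Unfold the sum over each
$G'(F)$-orbit in $Y^\circ(F)$. This gives $|\Pi|$ times the integral over
the corresponding $G'(\bA)$-orbit. These adelic orbits are disjoint, and
in each rational fiber of $s$ they fill the set where $\sum_v\inv_v=0$.
Hence
\begin{equation}\label{eqn:mean}
\Theta'_f(g)=q^{\langle\varkappa,\deg g\rangle}\sum_b|\sigma|
\sum_{s\in S(F)}\Psi_{f,b}(\sigma s),
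\end{equation}
where $\sigma$ is the image of $g$ in $S(\bA)$ and
$|\sigma|=\prod_i|\sigma_i|$.

We may assume that $f=\prod f_v\ge0$ depends only on $z$ modulo some
effective divisor $N$. First take $b=1$. For $v\notin N$, the local
factor $\Psi_v$ depends only on $\mathbf a=\ord_v\sigma\in{\mathbb N}^I$.
By the formula for the orders of $G'(k_v)$ and $H'(k_v)$ (compare
\cite[\S5]{BP10}), we have $\Psi_v(0)=1+O(q_v^{-2})$. By Lang--Weil,
$\Psi_v(\mathbf a)=1+O(q_v^{-1/2})$ if $|\mathbf a|=1$, and the integral
of $\Psi_v$ over $|\mathbf a|\ge2$ is $O(q_v^{-2})$. Taking finite
differences, we get
\[
\Psi_v=\sum_{\mathbf a}c_v(\mathbf a)\,1_{\pi^{\mathbf a}\cO_v^I},
\qquad
\sum_{\mathbf a}|c_v(\mathbf a)|\,q_v^{-|\mathbf a|}=1+O(q_v^{-3/2}).
\]
For $v\in N$, the function $\Psi_v$ is integrable and constant on the
cosets of $(1+N\cO_v)^I$. So $\Psi_{f,1}=\sum_Bc_B1_B$ on $S(\bA)$, where
each $B$ is a product of cosets of ideals, and
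$\sum|c_B|\vol(B)<\infty$. By Riemann--Roch, the quantity
$|\sigma|\cdot\#\{s\in S(F):\sigma s\in B\}$ is always $O(\vol(B))$, and
it tends to $\vol(B)$ as the $d_i$ tend to infinity. By dominated
convergence, the term $b=1$ of the sum in (\ref{eqn:mean}) is bounded and
tends to $\int f$.

For $b\ne1$, bound the local factors by their absolute values at a finite
set of places, and by $\Psi_v$ elsewhere. The same argument applies to
the resulting function. By Lemma \ref{lem:brauer}, each chosen place
multiplies the limit by at most $1-q_v^{-1}+O(q_v^{-3/2})$. Since
$\sum q_v^{-1}$ diverges, the term tends to zero.
\end{proof}

\section{Random points and their modifications}
\label{sec:modif}

Let $\Omega$ be the quotient of $G(\bA)\times Y^\circ(F)$ by the relation
$(g,y)\sim(g\gamma^{-1},\gamma y)$, $\gamma\in G(F)$. It carries a left
action of $G(\bA)$ and an invariant measure. For $\omega=(g,y)$ we put
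$z:=gy$. Let $\Omega_\delta$ be the subset where $\deg g=\delta$ and
$z\in Y(\bO)$. By Proposition \ref{prop:mean}, its volume is asymptotic
to a constant times $q^{\langle\varkappa,\delta\rangle}$. Let $P_\delta$
be the normalized measure on $\Omega_\delta$. Let $\mu_v$ be the multiple
of $|\varpi|_v$ that gives mass $1$ to $Y^\circ(\cO_v)$.

Fix a separating element $t\in F$, and a finite set of places $\Sigma_0$
containing its poles and ramification points. We shall enlarge $\Sigma_0$
when convenient. For $v\notin\Sigma_0$, we have $\cO_v=k_v[[\pi]]$ with
$\pi=t-t(v)$. Let $\rho_v$ be the contact order of $z_v$ with
$Y\setminus Y^\circ$. Fix dense open subsets $\cU_i$ of the variety of
pairs consisting of a point of $C$ and a jet transversal to $Y_i$. A
contact is \emph{simple, of type $i$}, if it defines a point of $\cU_i$.

\begin{lemma}\label{lem:local}
Under $P_\delta$, the following hold.

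\noindent
{\rm (i)} The point $z$ is independent of the class of $p_A(g)$ in
$A(\bA)/A(F)$.

\noindent
{\rm (ii)} The law of $(z_v)_{v\in\Sigma}$ is at most a constant times
$\prod_{v\in\Sigma}\mu_v$, uniformly in the finite set $\Sigma$.

\noindent
{\rm (iii)} With probability $1-o(1)$, the point $z$ is \emph{typical} in
the following sense: $\rho_v>0$ for at most $\log^2d$ places,
$\sum_{\deg v\le d^{1/4}}\rho_v\deg v\le d^{0.3}$, and all contacts at
places of degree $>d^{1/4}$ are simple.
\end{lemma}

\begin{proof}
Formula (\ref{eqn:mean}) holds for any bounded measurable $f$, and its
right-hand side involves only $\deg g$ and $\sigma$. This gives (i).
Averaging it over $\sigma$ shows that the law of $z$ is at most a
constant times the restriction of $\prod\mu_v$ to
$\{z\in Y(\bO):\deg s_i(z)=d_i\}$. By the proof of Proposition
\ref{prop:mean}, the mass of such a set is bounded for all values of the
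$d_i$. Integrating over the places outside $\Sigma$ gives (ii). Finally,
a contact has $\mu_v$-measure $O(q_v^{-1})$, and a non-simple one has
measure $O(q_v^{-2})$. So (iii) follows from (ii) and Markov's
inequality.
\end{proof}

By reduction theory \cite{Ha69}, each double coset
$x\in G(\bO)\backslash G(\bA)/G(F)$ has a representative
$g_x=c\,\lambda(\pi_{v_0})$. Here $v_0\in\Sigma_0$ is fixed, $\lambda$ is
a cocharacter of a fixed split maximal torus, and $c$ lies in a fixed
finite set of adeles that are trivial outside $\Sigma_0$. We put
$\depth(x):=1+|\bar\lambda|$, where $\bar\lambda$ is the image of
$\lambda$ in $\bar G$. We call $x$, and any point above it,
\emph{shallow} if $\depth(x)\le d^{1/3}$. There are $d^{O(1)}$ shallow
cosets of degree $\delta$. The group $G(\bO)\cap g_xG(F)g_x^{-1}$ has
order $q^{O(\depth x)}$.

For a $\bar G$-module $V$ and a non-zero $u\in V_F$, put
\[
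\deg_g u:=-\sum_v\log_q\|g_vu\|_v .
\]
This depends only on the line $Fu$, whose height is $-\deg_1u\ge0$. We
have $\deg_{g_x}u=\deg_1u+O(\depth x)$. If $V$ is faithful, then
$\depth(x)\ll1+\max(0,\max_u\deg_{g_x}u)$.

In each $G(\bO)$-orbit in $\Omega_\delta$, we choose once and for all a
point of the form $(g_x,y)$. From now on, $y=y(\omega)$ denotes the
resulting function on $\Omega_\delta$. This point lies in $Y(\cO_v)$ for
$v\notin\Sigma_0$. If $\omega$ is shallow, the coordinates of $y$ have
poles of order $O(d)$ on $\Sigma_0$.

Fix $l\ge0$ and write $J=J^l$. The Taylor expansion
$t\mapsto t+\epsilon$ defines maps $\partial:Y(F_v)\to JY(F_v)$ and
homomorphisms $\partial:G(F_v)\to JG(F_v)$, compatible with $F$-points.
For $v\notin\Sigma_0$, they preserve integral points, and $\partial z$
modulo $v$ is the same datum as $z$ modulo $\pi^{l+1}$. For a
$J\bar G$-module $V$, we define $\deg_g$ by means of $\partial g$. It
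changes by $O(1)$ when $g$ is multiplied on the left by $G(\bO)$, and
again $\deg_{g_x}u=\deg_1u+O(\depth x)$. We embed $Y$ in a $G$-module, so
that $JG$ acts linearly on an affine space containing $JY$.

We may now state the two main steps of the proof.

\begin{proposition}\label{prop:cusp}
With $P_\delta$-probability $1-o(1)$, the point $\omega$ is shallow.
\end{proposition}

\begin{proposition}\label{prop:conc}
Fix $l$ and $\theta<1$. If $\cZ$ is a proper closed subset of
$(JY^\circ)_{\bar F}$ of degree at most $\exp(d^\theta)$, then
$P_\delta(\partial y\in\cZ)=o(1)$.
\end{proposition}

They are proved in Sections \ref{sec:cusp} and \ref{sec:conc}. We first
construct transformations that almost preserve $P_\delta$. The pole order
of a Laurent series is the opposite of its valuation; it may be negative.

\begin{lemma}\label{lem:moves}
Given $l$, there exist a finite extension $k_0$ of $k$, an affine
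$k_0$-variety $\cW=\Spec R$, and $w_1,\dots,w_M\in G(R((\pi)))$ with the
following properties.

\noindent
{\rm (a)} We have $w_jy_0\in Y(R[[\pi]])$. Either this arc lies in
$Y^\circ$, or the jets of its image in $X$ (of an order large enough for
{\rm (A)}) define a flat morphism $\cW\to\cT_i$ for some $i$.

\noindent
{\rm (b)} For each simple factor of the adjoint group, some $w_j$ has
non-integral image in that factor at every point of $\cW$.

\noindent
{\rm (c)} Let $V$ be a $J\bar G$-module, and let $u\in V_{\bar k}$ span a
line that is not $J\bar G$-stable. Then the pole orders of the series
$\partial(w_j)u$ over $\cW_{\bar k}$ have sum at least $1$.
\end{lemma}

\begin{proof}
Let $K$ be an algebraically closed extension of $k$ of infinite
transcendence degree. Let $\phi:\bP^1_K\to X$ be the generic member of a
family as in (B). Its jets at $0$ and $1$ are generic and independent,
and $\phi(\infty)\in U$. At each point where it meets $X\setminus U$, its
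jet is a generic point of some $\cT_i$.

By Steinberg's theorem, $H$-torsors over $K(t)$ are trivial. Since $H_K$
is rational, they satisfy weak approximation. So $\phi$ lifts to an
element of $G_1(K(t))$ which is regular at $0,1,\infty$, and whose
$l$-jets at $0$ and $1$ are generic and independent. Multiplying by an
element of $T(K(t))$, we get $g\in G(K(t))$ with $gy_0\in Y(K[t])$. Let
$x_1,\dots,x_M\in K$ be the points at which $g$ is not regular, and put
$w_j:=g(x_j+\pi)$. These series are defined over a finitely generated
subring $R$ of $K$. We take for $k_0$ the algebraic closure of $k$ in its
fraction field.

After enlarging $R$, (a) holds by generic flatness. So does (b), because
the image of $g$ in each simple factor is non-constant and regular at
$\infty$. For (c), note that the image of $\partial g$ in $J\bar G$ is
regular outside the $x_j$, including at $\infty$. So the sum in question
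is the degree of the map $\bP^1\to\bP(V)$ defined by $\partial(g)u$. If
this map is constant, then the line of $u$ is stable under
$\partial g(0)^{-1}\partial g(1)$, which is a generic point of
$J\bar G$.
\end{proof}

Let $v\notin\Sigma_0$ be a place with a chosen embedding $k_0\to k_v$,
and let $\omega_0\in\Omega$ satisfy $z_v\in Y^\circ(\cO_v)$. The
\emph{modification of type $j$ at $v$} is the random point
\begin{equation}\label{eqn:modif}
\kappa'\,w_j(\xi)\,\kappa\,\omega_0 .
\end{equation}
Here $\xi\in\cW(k_v)$ and $\kappa'\in G(\cO_v)$ are uniformly
distributed, and $\kappa$ is uniformly distributed among the elements of
$G(\cO_v)$ such that $\kappa z_v=y_0$.

Fix $\eta\in(0,1]$. For a \emph{modification of scale $m$}, we first
choose $\mathbf e=(e_1,\dots,e_M)$ uniformly among the tuples of
multiples of $[k_0:k]$ in $[m,(1+\eta)m]$. We then choose a uniformly
random place $v_j$ of each degree $e_j$, and perform the modification of
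type $j$ at $v_j$ for all $j$. The result is written $\alpha\omega_0$,
with $\alpha\in G(\bA)$. The degree $\delta(\mathbf e)$ of $\alpha$
depends only on $\mathbf e$, and is $O(m)$. We discard the outcomes in
which two places coincide or some $z_{v_j}$ is not in
$Y^\circ(\cO_{v_j})$.

\begin{proposition}\label{prop:tk}
Fix $0<\theta<\theta'<1$. Choose $m$ uniformly among the powers of $4$ in
$[d^\theta,d^{\theta'}]$, then $\mathbf e$ as above, and then $\omega_0$
according to $P_{\delta-\delta(\mathbf e)}$. Then the law of
$\alpha\omega_0$ differs from $P_\delta$ by $o(1)$ in total variation.
\end{proposition}

\begin{proof}
Let $\vartheta_{j,v}$ be the density of the law of $\kappa'w_j(\xi)y_0$
with respect to $\mu_v$. By Lemma \ref{lem:moves}(a) and (A), either it
is the indicator function of $Y^\circ(\cO_v)$, or it vanishes there and
is $O(q_v)$.

Over the orbit $G(F_v)y_0$, disintegrate the invariant measure of
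$\Omega$ as $\int\nu_{z}\,d\mu_v(z)$. Then
$g_*\nu_z=|\varkappa(g)|\,\nu_{gz}$ for $g\in G(F_v)$. So
(\ref{eqn:modif}) takes the restriction of this measure to
$\{z_v\in Y^\circ(\cO_v)\}$ to the measure with density
$|\varkappa(w_j)|\,\vartheta_{j,v}(z_v)$. By Proposition
\ref{prop:mean}, the factor $|\varkappa(w_j)|$ is asymptotically the
ratio of the volumes of the two spaces $\Omega_\delta$ involved. Hence,
for given $m$, the law of $\alpha\omega_0$ has density $(1+o(1))W_m$ with
respect to $P_\delta$, where $W_m$ is the average of
$\prod_j\vartheta_{j,v_j}(z_{v_j})$ over the choice of distinct places.

By Lemma \ref{lem:local}(ii), the discarded outcomes have probability
$o(1)$, so $\bE W_m=1+o(1)$. The same computation for two successive
modifications gives $\bE W_mW_{m'}=1+o(1)$ for $m\ne m'$. Each place $v$
is chosen with probability $O(q_v^{-1})$. Thus $W_m\ll(1+n_m)^M$, where
$n_m$ is the number of contacts of $z$ with degree in $[m,2m]$. By Lemma
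\ref{lem:local}(ii), $n_m$ has bounded moments, so $\bE W_m^2=O(1)$. As
the number of scales tends to infinity, the average of the $W_m$ tends to
$1$ in $L^2$.
\end{proof}

\section{Proof of Proposition \ref{prop:cusp}}
\label{sec:cusp}

Let $V_1$ be a faithful $\bar G$-module, and $V$ its exterior algebra.
For $\omega=(g,y)$, let $\nu(\omega)\ge0$ be the maximum of $\deg_gu$
over the non-zero $u\in V_F$ that are fixed by the isotropy group $H'_y$
of $y$ in $G'$. We proceed in four steps.

\medskip
\noindent
\emph{Step 1.} We claim that it suffices to show that $\nu\ll d^{0.3}$
with probability $1-o(1)$.

We use quantitative non-divergence in the following form. Fix a place $v$
and a morphism $\psi:\mathbf A^a\to G'$. Let $B\subset F_v^a$ be a ball,
$g\in G(\bA)$ and $\nu\ge0$. Assume that every subspace
$W\subset V_{1,F}$ satisfies $\deg_{\psi(\mathbf x)g}(\det W)\le\nu$ for
some $\mathbf x\in B$. Consider the proportion of $\mathbf x\in B$ such
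that $\deg_{\psi(\mathbf x)g}u>\nu+R$ for some $u\in V_{1,F}$. Then this
proportion tends to $0$ as $R\to\infty$, uniformly in $B$, $g$ and $\nu$.
This is the theorem on posets \cite[Thm.~4.1]{KM98}, in its ultrametric
version \cite{KT07}, applied to the poset of subspaces as in
\cite[\S5]{KM98}.

The group $H'$ is generated by connected unipotent subgroups. So we may
take for $\psi$ a dominant morphism to $H'$ with $\psi(0)=1$. Choose $v$
of large degree, so that $z_v\in Y^\circ(\cO_v)$ with probability close
to $1$. By $G(\cO_v)$-invariance, we may condition on $z_v=y_0$. The
conditional measure and the function $\nu$ are both invariant under
$H'(F_v)$.

For given $\omega$, only finitely many $W$ satisfy $\deg_g(\det W)>0$.
For each of them, either $\det W$ is fixed by $H'_y$, or the polynomial
map $\mathbf x\mapsto\psi(\mathbf x)g_v\det W$ is unbounded. So the above
assumption holds with $\nu=\nu(\omega)$ for all large balls. Averaging
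over $\omega$ and letting $B$ grow, we see that
$\depth(\omega)\ll\nu(\omega)+R$ outside a set whose probability tends to
$0$ as $R\to\infty$. This proves the claim.

\medskip
\noindent
\emph{Step 2.} We express $\nu$ in terms of local data. The torus
$A=H/H'$ acts on $E:=V^{H'}$. The formula $c(gy_0):=g\circ p_A(g)^{-1}$
defines a morphism $c:Y^\circ\to\operatorname{Hom}(E,V)$. Each $c(y)$ is
injective with image $V^{H'_y}$, and $g\,c(y)=c(gy)\,p_A(g)$. So $\nu$ is
the maximal degree of a line subbundle of the vector bundle $\cE$ on $C$
with generic fiber $E_F$ and local lattices
\[
\{u\in E_{F_v}: c(z_v)\,p_A(g_v)\,u\in V(\cO_v)\}.
\]
The map $p_A$ has a section, and the law of $z$ is $G(\bO)$-invariant.
So by Lemma \ref{lem:local}(i), we may assume that $p_A(g)$ is a given
idele, trivial outside $\Sigma_0$ and with valuations $O(d)$. The
lattices $p_A(g_v)^{-1}E(\cO_v)$ define a bundle $\cE_0$. It is a direct
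sum of line bundles of degrees $\langle\chi,\delta\rangle$, where $\chi$
runs over the weights of $E$. The lattices of $\cE$ and $\cE_0$ at $v$
are within $\pi^{\pm O(\rho_v)}$ of each other. At a simple contact, the
lattice of $\cE$ depends only on a jet of $z_v$ of bounded order. We
define the $\cU_i$ with jets of that order.

Assume that $z$ is typical. Its \emph{pattern} is the list
$(i_j,e_j)_{j\le n}$ of the types and degrees of its contacts at places
of degree $>d^{1/4}$. There are $\exp(O(\log^3d))$ patterns, and we fix
one of them. Note that $\sum_{i_j=i}e_j=d_i+O(d^{0.3})$. The contacts are
represented by points $\xi_j\in\cU_{i_j}(\bF_{q^{e_j}})$. By Lemma
\ref{lem:local}(ii), the probability that $\xi=(\xi_j)$ lies in a given
set is at most $e^{O(n+1)}$ times the proportion of that set.

Over $\bar k$, the $j$th contact splits into the points $\Fr^a(\xi_j)$,
$0\le a<e_j$, where $\Fr$ is the $q$-Frobenius. We now drop the last
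$a_0:=\lceil d^{1/8}\rceil$ of them. Let $K\supset k$ be algebraically
closed, and let $\xi\in\prod_j\cU_{i_j}(K)$. Assume that $t$ takes
distinct values at the points
\begin{equation}\label{eqn:points}
\Fr^a(\xi_j),\qquad 0\le a<e_j-a_0 .
\end{equation}
Let $\cE(\xi)$ be the bundle on $C_K$ obtained from $\cE_0$ by making the
above change of lattice at these points only. For the actual contacts of
$z$, the maximal slope of $\cE(\xi)$ is at least $\nu-O(d^{0.3})$.

\medskip
\noindent
\emph{Step 3.} We claim that if $\xi$ is the geometric generic point,
then all slopes of $\cE(\xi)$ are at most $O(d^{0.3})$.

Let $\Fr$ act on $K(C)$ through $K$. Its fixed field is $F$. It shifts
the index $a$ in (\ref{eqn:points}) by one. Thus $\cE(\xi)$ and its
Frobenius transform differ at $2n$ points at most, and
\[
\deg(\Fr W)=\deg(W)+O(n)
\]
for every subspace $W$ of the generic fiber. Suppose that the slopes of
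the Harder--Narasimhan filtration drop by $R$ after some step $W$. Then
every other subspace of the same dimension has degree at most
$\deg(W)-R$. So $\Fr W=W$ if $R$ exceeds a suitable constant times $n$.
Let $W$ be the first step with such a drop, or the whole space if there
is none. Then $W$ is defined over $F$, and the maximal slope exceeds the
slope of $W$ by $O(n)$ at most. It remains to bound $\deg(W)$.

Let $\rho=\dim W$ and let $u\in\wedge^\rho E_F$ span $\det W$. Let
$m_i(u)$ be the pole order of $(\wedge^\rho c)u$ along $Y_i$; these
integers are bounded. Each point (\ref{eqn:points}) is generic in
$\cU_{i_j}$, and $W$ is defined over $F$. Hence
\[
\deg(W)=\deg_{\cE_0}(W)-\sum_im_i(u)\,d_i+O(d^{0.3}).
\]
The function $m_i$ defines a filtration of $\wedge^\rho E$, which is
defined over $k$ and stable under $A$. Choose a weight $\chi$ for which
the component $u_\chi$ is non-zero. Expand $u_\chi$ in a basis of $F$
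over $k$, and let $u'\in\wedge^\rho E$ be a non-zero coefficient. Then
$m_i(u')\le m_i(u)$ and $\deg_{\cE_0}(W)\le\langle\chi,\delta\rangle$.

The function $\prod_is_i^{m_i(u')}(\wedge^\rho c)u'$ is regular and
non-zero on $Y$, and has $Z$-weight $\sum_im_i(u')\chi_i-\chi$. Since
$\delta\in\cC$, we obtain
$\langle\chi,\delta\rangle\le\sum_im_i(u')d_i$. So
$\deg(W)\le O(d^{0.3})$, as claimed.

\medskip
\noindent
\emph{Step 4.} We now specialize. By Step 3, there is an integer
$n_0\ll d^{0.3}$ such that $H^0(\cE(\xi)(-n_0v_0))=0$ for generic $\xi$.
We express this space as the kernel of a matrix.

Let $b$ bound the changes of lattice at simple contacts. Multiply
sections by $\prod(t-t(\theta))^b$, where $\theta$ runs over the points
(\ref{eqn:points}). This embeds our space into the space of sections of a
twist of $\cE_0$ by a divisor of degree $O(d)$, supported on $\Sigma_0$
and independent of $\xi$. Push forward by $t:C\to\bP^1$. The image is
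then cut out by one block of conditions for each $\theta$: the Taylor
expansion of order $2b$ at $t(\theta)$ must lie in a subspace that
depends algebraically on $\theta\in\cU_i$ alone. After shrinking the
$\cU_i$ once and for all, we may assume that they are affine and that
these subspaces are defined by fixed matrices of regular functions. Each
block then has a bounded number of rows, and its entries are polynomials
of degree $O(d)$ in the coordinates of $\theta$.

Take a maximal minor that is non-zero at the generic point. Multiply it
by the product of the differences of the values $t(\theta)$. We get a
non-zero regular function on $\prod_j\cU_{i_j}$, of degree
$O(d\,q^{e_j-a_0})$ in $\xi_j$. It vanishes on a proportion at most
$\exp(O(\log^2d))\,q^{-a_0}$ of the points of
$\prod_j\cU_{i_j}(\bF_{q^{e_j}})$. At all other points, $\cE(\xi)$ is
defined and $H^0(\cE(\xi)(-n_0v_0))=0$, so that $\nu\ll d^{0.3}$. The sum
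of the exceptional probabilities over all patterns is
$\exp(O(\log^3d))\,q^{-a_0}=o(1)$. This completes the proof.

\section{Proof of Proposition \ref{prop:conc}}
\label{sec:conc}

We use the modifications given by Lemma \ref{lem:moves} for the given
$l$. Pole orders of elements of $G$ are measured in a fixed closed
embedding into a special linear group. Let $c_0$ bound the pole orders of
$w_j(\xi)^{\pm1}$ and of $w_j(\xi)\kappa\,w_{j'}(\xi')^{-1}$, for all
$j,j',\xi,\xi'$ and all integral $\kappa$. We begin with two lemmas.

\begin{lemma}\label{lem:drift}
Fix a $J\bar G$-module $V$ and $\theta>1/3$. If $\eta$ is small enough,
then the following holds for large $d$. Let
$\omega_0=(g_x,y)\in\Omega_\delta$ be shallow. Let $L\subset V_F$ be a
line of height at most $d$ that is not $J\bar G$-stable. Then, for any
$m\ge d^\theta$ and any $\mathbf e$, a modification of scale $m$
satisfies $\deg_{\alpha g_x}L\le-m/2$ with probability
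$1-O(q^{-m/2})$.
\end{lemma}

\begin{proof}
Let $V_{j,a}\subset V_{k_0}$ be the subspace of those $u$ for which
$\partial(w_j)hu$ has pole order at most $a$, identically on
$\cW\times JH$. For each $j$ this is a finite filtration, stable under
$JH$. So it defines a $JG$-equivariant filtration of the trivial bundle
with fiber $V$ on $JY^\circ=JG/JH$. Let $a_j$ be the level of $L$ in the
fiber at $\partial y$. These integers are bounded. By Lemma
\ref{lem:moves}(c), the levels of a non-stable line have sum at least $1$
at all $\bar k$-points, hence at all geometric points. Thus
$\sum_ja_j\ge1$.

Since $\partial y$ and $L$ have height $O(d)$, all but $O(d)$ places $v$
satisfy the following: $y\in Y^\circ(\cO_v)$, and the reduction of
$(\partial y,L)$ has the same levels. Let $v$ be such a place, let $u$ be
a generator of $L$ that is primitive at $v$, and let $\kappa$ be as in
(\ref{eqn:modif}). Then $\partial(\kappa)u$ is a power series with
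coefficients in $V_{j,a_j}$. Its constant term is $hu_0$, where $h$ is
uniform in $JH(k_v)$ and $u_0\notin V_{j,a_j-1}$. So
$\partial(w_j(\xi)\kappa)u$ has pole order at most $a_j$. Its coefficient
of $\pi^{-a_j}$ is a non-zero function of bounded degree of $(\xi,h)$, so
it vanishes with probability $O(q_v^{-1})$. With the stated probability,
we therefore have
\[
\deg_{\alpha g_x}L=\deg_{g_x}L-\sum_ja_je_j\le O(d^{1/3})-m+O(\eta m).
\qedhere
\]
\end{proof}

We say that a subset $\Gamma$ of $G(F)$ \emph{spans} a $J\bar G$-module
$V$ if the algebra generated by $\partial\Gamma$ in $\End(V_F)$ contains
the image of $J\bar G$. Then $\Gamma$ spans all direct summands of $V$.
Also, a matrix coefficient of $V$ is zero if it vanishes on all words in
$\partial\Gamma$ of length at most $(\dim V)^2$.

\begin{lemma}\label{lem:group}
There is a $J\bar G$-module $V$ with the following property. Let
$\Gamma\subset G(F)$ and $g\in G(\bA)$ be such that all elements of
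$g\Gamma g^{-1}$ have pole order at most $c_0$ at every place. If
$\Gamma$ spans $V$, then the Zariski closure of the group generated by
$\partial\Gamma$ contains $JG'$.
\end{lemma}

\begin{proof}
We take for $V$ the direct sum of finitely many modules, specified below
independently of $\Gamma$. Let $\Delta$ be the closure of the image of
our group in $(J\bar G)_{\bar F}$.

We first show that $\Delta$ contains a maximal torus of $J\bar G$. Let
$\bar T$ be a split maximal torus of $\bar G$. Let $T_1\subset\bar T$ be
conjugate to a maximal torus of the image of $\Delta$ in $\bar G$. For a
word $\gamma$ in $\Gamma$, the semisimple part of its image is conjugate
to some $\tau\in\bar T(\bar F)$ having a power in $T_1$. The coordinates
of $\tau$ lie in an extension of $F$ of bounded degree. The valuations of
$\tau$ at the places of this extension are vectors in $X_*(T_1)_\bQ$. Let
$\Lambda_n$ be the span of these vectors, for all words of length at most
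$n$. By the bound on pole orders, $\Lambda_n$ belongs to a finite list of
subspaces that depends only on $n$ and $c_0$.

Suppose that $\Lambda_n\neq X_*(\bar T)_\bQ$. Choose a character
$\chi\ne0$ vanishing on $\Lambda_n$, again from a finite list. If
$\Lambda_{n'}=\Lambda_n$, then for words of length at most $n'$, the
value $\chi(\tau)$ is a unit at all places. So it is a root of unity of
order dividing a fixed integer $n_1$. The product of the Weyl conjugates
of $\chi^{n_1}-1$ extends to a non-zero class function on $\bar G$, which
vanishes on these words. Include in $V$ a module having this function as
a matrix coefficient, for each $\chi$ in the list. We get a contradiction
for some $n'$ depending only on $n$. Repeating this at most $\dim\bar T$
times, we find that $T_1=\bar T$. The kernel of $J\bar G\to\bar G$ is
unipotent, so $\Delta$ contains a maximal torus of $J\bar G$.

Let $\Delta_1$ be the subgroup generated by the maximal tori of $\Delta$.
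It is a product of at most $2\dim J\bar G$ conjugates of $\bar T$. Hence
it is the zero set of a space of polynomials of bounded degree. Include
in $V$ the module of all polynomials of that degree, with the conjugation
action. Since $\Delta$ normalizes $\Delta_1$, so does $J\bar G$. Taking
commutators with $\bar T$, we see that $\Delta_1$ contains the jet groups
of all root subgroups. These generate $JG'$, which is perfect. As $JZ$ is
central in $JG$, the assertion follows by taking commutators once more.
\end{proof}

We now prove Proposition \ref{prop:conc}. Suppose that it fails, and take
a counterexample in which $\dim\cZ$ is minimal, over all $\theta<1$ and
all sequences $\delta$. We may assume that $\theta>1/3$, that $\cZ$ is
equidimensional, and that $P_\delta(\partial y\in\cZ)\gg1$.

\medskip
\noindent
\emph{Step 1.} We may discard the components of $\cZ$ that are stable
under $JG'$. Indeed, their union is the preimage of a proper closed
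subset of $JS$. On it, a non-zero polynomial of degree
$\exp(O(d^\theta))$ in the jets of the $s_i$ vanishes.

Fix a shallow coset $x$. Then $s_i(y)$ is a section of a line bundle of
degree $d_i$ that depends only on $x$, and its divisor is that of
$s_i(z)$. By Lemma \ref{lem:local}, a given tuple of sections arises from
a typical $z$ with probability at most $q^{-\sum d_i+O(d^{0.3})}$. By
Riemann--Roch, there is a place $v$ with $\deg v\gg d$ such that the
tuples of sections are uniformly distributed modulo $\pi^{l+1}$. Scale
our polynomial to be primitive at a place above $v$, and reduce it. We
see that it vanishes on a proportion at most $\exp(O(d^\theta))/q_v$ of
the tuples. Summing over $x$ gives a probability $o(1)$.

\medskip
\noindent
\emph{Step 2.} To each shallow $\omega$ with $\partial y\in\cZ$, attach a
\emph{label} $\lambda=(x,\cZ_\lambda)$, where $x$ is its double coset and
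$\cZ_\lambda$ is a component of $\cZ$ containing $\partial y$. There are
$\exp(O(d^\theta))$ labels.

Let $V$ be as in Lemma \ref{lem:group}. Fix numbers
$\theta<\theta_1<\dots<\theta_n<1$, where $n=(\dim V)^2+1$. Let
$\Gamma_x(i)$ be the set of those $\gamma\in G(F)$ such that
$g_x\gamma g_x^{-1}$ has pole order at most $c_0$ everywhere, and is
integral outside a set of places of total degree at most $d^{\theta_i}$.
This set has $\exp(O(d^{\theta_i}))$ elements, and their images in
$\bar G$ have height $O(d^{\theta_i})$. Let $\Gamma_\lambda(i)$ be the
subset of those $\gamma$ for which $\partial\gamma$ stabilizes
$\cZ_\lambda$.

Call $\omega$ \emph{regular} if every $\gamma\in\Gamma_x(n)$ such that
$\partial(\gamma y)\in\cZ_\lambda$ lies in $\Gamma_\lambda(n)$. If
$\omega$ is not regular, then $\partial y$ lies in a proper intersection
$\cZ_\lambda\cap(\partial\gamma)^{-1}\cZ_\lambda$. By B\'ezout's theorem,
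the union of all these intersections has degree
$\exp(O(d^{\theta_n}))$, and its dimension is less than $\dim\cZ$. By
minimality, the irregular points have probability $o(1)$.

\medskip
\noindent
\emph{Step 3.} Let $\cA_\lambda(i)\subset\End(V_F)$ be the algebra
generated by $\partial\Gamma_\lambda(i)$. For each label, we have
$\cA_\lambda(i)=\cA_\lambda(i+1)$ for some $i<n$. Passing to a
subsequence, we may fix $i$ so that the regular points whose label
satisfies this equality have probability $\gg1$. Call these points
\emph{good}.

For such a label, consider the line $L_\lambda:=\det\cA_\lambda(i)$ in
the exterior algebra of $\End(V_F)$, on which $J\bar G$ acts by left
multiplication. This line has height $O(d^{\theta_i})$, since the algebra
is spanned by words of bounded length. It is stable under
$\partial\Gamma_\lambda(i+1)$. It is not stable under $J\bar G$, by Step
1 and Lemma \ref{lem:group}.

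\medskip
\noindent
\emph{Step 4.} Choose $\eta$ as in Lemma \ref{lem:drift} for this
exterior algebra. Apply Proposition \ref{prop:tk} with two exponents
lying strictly between $\theta_i$ and $\theta_{i+1}$. Together with
Proposition \ref{prop:cusp}, this yields $m$, $\mathbf e$ and a shallow
point $\omega_0=(g_{x_0},y_1)$ such that $\alpha\omega_0$ is good with
probability $\gg1$. Hence, with probability at least
$\exp(-O(d^\theta))$, the point $\alpha\omega_0$ is good and has a given
label $\lambda=(x,\cZ_\lambda)$.

For these $\alpha$, write $\alpha g_{x_0}=\kappa_\alpha g_x\gamma_\alpha$
with $\kappa_\alpha\in G(\bO)$, $\gamma_\alpha\in G(F)$ and
$y(\alpha\omega_0)=\gamma_\alpha y_1$. Given two of them, put
$\gamma:=\gamma_{\alpha'}\gamma_\alpha^{-1}$. Then
\[
g_x\gamma g_x^{-1}=\kappa_{\alpha'}^{-1}\alpha'\alpha^{-1}\kappa_\alpha ,
\]
so $\gamma\in\Gamma_x(i+1)$. Moreover, $\gamma$ takes $y(\alpha\omega_0)$
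to $y(\alpha'\omega_0)$. By regularity, $\gamma\in\Gamma_\lambda(i+1)$.
Therefore the line $L:=(\partial\gamma_\alpha)^{-1}L_\lambda$ does not
depend on $\alpha$. It has height $O(m)$ and is not $J\bar G$-stable. For
all our $\alpha$, it satisfies
\[
\deg_{\alpha g_{x_0}}L=\deg_{g_x}L_\lambda+O(1)\ge-O(d^{\theta_i})>-m/2 .
\]
By Lemma \ref{lem:drift}, this has probability $O(q^{-m/2})$. Since
$m>d^{\theta_i}$ and $\theta_i>\theta$, we have reached a contradiction.

\section{Proofs of Theorems \ref{thm:count}, \ref{thm:equi} and
\ref{thm:manin}}
\label{sec:proofs}

We now use the modifications given by Lemma \ref{lem:moves} for $l=0$,
with $\eta=1$. We then fix a new integer $l$, large enough that
conjugation by any $w_j(\xi)$ takes the elements congruent to $1$ modulo
$\pi^{l+1}$ to integral elements. Put $n:=\dim J^lY$. For an effective
divisor $N$, let $K(N)$ be the principal congruence subgroup of level $N$
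of $G(\bO)$.

The first lemma is a form of the global determinant method (see
\cite{Sa23}).

\begin{lemma}\label{lem:det}
Let $P$ be a probability measure on a finite set of points of $F^n$ that
are integral outside $\Sigma_0$ and have poles of order $O(d)$ on
$\Sigma_0$. Let $e$ be large, and let $\varepsilon$ be the largest mass
of a hypersurface of degree at most $q^e$. For a place $v$ of degree $e$,
let $B_v\subset k_v^n$ be the set of residue classes of mass greater than
$d^{2n}q_v^{-n}$. Then the average of $P(B_v)$ over $v$ is at most
$\varepsilon+O(d^{-1/2})$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon<1$. Let $n'\asymp q^{en}$ be the number
of monomials of degree at most $q^e$. Draw $n'$ points in succession,
each according to $P$ conditioned to avoid a hypersurface of degree at
most $q^e$ through the previous points. Then the determinant $\Delta$ of
the monomials at these points is non-zero. Its polar divisor has degree
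$O(n'q^ed)$.

Let $\rho_v$ be the proportion of our points that reduce into $B_v$. Its
expectation is at least $P(B_v)-\varepsilon$. By Taylor expansion, a
residue class containing $a$ of the points contributes at least
$ca^{1+1/n}-a$ to $\ord_v\Delta$, for some constant $c>0$. Since
$|B_v|\le d^{-2n}q^{en}$, convexity gives
\[
\ord_v\Delta\ge n'\big(c'd^2\rho_v^{1+1/n}-1\big)
\]
with $c'>0$. There are about $q^e/e$ places of degree $e$. By the product
formula, the average of $\rho_v^{1+1/n}$ is $O(1/d)$, and the lemma
follows.
\end{proof}

The second lemma is a spectral gap estimate.

\begin{lemma}\label{lem:hecke}
Let $v_1,\dots,v_M$ be distinct places of degree at least $m$, at which
modifications are defined. Put $w=\prod_jw_j(\xi_j)$ with
$\xi_j\in\cW(k_{v_j})$, and $K'=\prod_jG'(\cO_{v_j})$. Let $\Phi$ be a
$K(N)$-invariant function on $[G]$ with $|\Phi|\le1$, where $N$ is
disjoint from the $v_j$. Then
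\[
\int_{K'}\Phi(w\kappa g)\,d\kappa
=\Phi'(wg)+O\big(q^{-m/2+O(\deg N+\depth g)}\big).
\]
\end{lemma}

\begin{proof}
Let $G_i$ be a simple factor of $G'$. Consider the orthogonal complement
of the $G_i(\bA)$-invariants in $L^2(G'(\bA)/G'(F))$. By strong
approximation, it has no $G_i(F_v)$-invariant vectors. Let $K_1$ and
$K_2$ be distinct hyperspecial subgroups of $G_i(F_v)$ at bounded
distance. We claim that the product of the projections onto their
invariants has norm $O(q_v^{-1/2})$.

For $\SL_2$, this holds because our representation is tempered at $v$
(see \cite{Dr88,LL79}). In higher rank, we argue as in \cite{DJ02}. On
the vectors fixed by an Iwahori subgroup, let $p_s$ be the projection
onto the invariants of the parahoric subgroup of a simple affine
reflection $s$. Any two of these reflections generate a finite group. The
representations of the corresponding Hecke algebra of rank two show that
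$p_sp_{s'}$ is within $O(q_v^{-1/2})$ of the projection onto the common
invariants. Thus the $p_s$ commute up to $O(q_v^{-1/2})$, and the
operator $D=\sum_s(1-p_s)$ satisfies $D^2\ge(1-O(q_v^{-1/2}))D$. As $D$
is injective, $D\ge1/2$ for large $q_v$. So any product of bounded length
that involves all the $p_s$ has norm $O(q_v^{-1/2})$. The normalized
Hecke operator of $s$ is $p_s+O(q_v^{-1})$. Since $K_1\ne K_2$, a
coefficient between a $K_1$-fixed and a $K_2$-fixed unit vector is a
coefficient of such a product, up to $O(q_v^{-1})$. This proves the
claim.

The function $h\mapsto\Phi(whg)$ on $G'(\bA)/gG'(F)g^{-1}$ is invariant
under $w^{-1}K'w$, and has mean $\Phi'(wg)$. By the claim and Lemma
\ref{lem:moves}(b), its $K'$-average is within $O(q^{-m/2})$ of that mean
in $L^2$. This average is invariant under $K(N)\cap G'(\bA)$, and the
orbit of the base point under this group has measure at least
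$q^{-O(\deg N+\depth g)}$. The pointwise bound follows.
\end{proof}

These lemmas bound the density of our random bundle, up to a power of
$d$:

\begin{proposition}\label{prop:density}
Let $\deg N\le d^{1/2}$. For each $\zeta\in Y(N)$, let
$B_\zeta\subset[G]_\delta$ be a $K(N)$-invariant set of measure at most
$d^{-2nM-1}$ in every $G'(\bA)$-orbit. Then
$P_\delta(g\in B_{z\bmod N})=o(1)$.
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:tk} with the exponents $0.6$ and $0.7$. It
suffices to bound the probability of our event for $\alpha\omega_0$, with
$\mathbf e$ given and $\omega_0=\kappa_0(g_x,y)$ shallow. The places
$v_j$ do not meet $N$. Partition the sample space into cells according to
$x$, $\kappa_0\bmod N$ and $z\bmod N$. Let $\zeta_j\in J^lY(k_{v_j})$ be
the reduction of $\partial y$.

By the choice of $l$, the probability that $\alpha\omega_0$ lies in our
event depends only on the cell, the places and the $\zeta_j$. Call it
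$\psi(\zeta_1,\dots,\zeta_M)$. If the $\zeta_j$ were independent and
uniform in $J^lY^\circ(k_{v_j})$, then the elements $\kappa$ in
(\ref{eqn:modif}) would be uniform modulo $\pi^{l+1}$. So by Lemma
\ref{lem:hecke}, the mean of $\psi$ for the uniform measure is
$O(d^{-2nM-1})$.

Fix a dominant morphism $J^lY\to\mathbf A^n$. Given $v_1,\dots,v_{j-1}$,
refine the cells according to $\zeta_1,\dots,\zeta_{j-1}$. There are
$\exp(O(d^{0.7}))$ refined cells. In each of them, apply Lemma
\ref{lem:det} with $e=e_j$ to the conditional law of the image of
$\partial y$. Choose in each cell a hypersurface of largest mass. The
union of their preimages has degree at most $\exp(d^{0.8})$. So by
Proposition \ref{prop:conc}, the average of $\varepsilon$ over the cells
is $o(1)$. Hence, outside an event of probability $o(1)$, the observed
value of $\zeta_j$ has conditional probability at most
$d^{2n}q_{v_j}^{-n}$.

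Multiplying over $j$, the observed value of $(\zeta_1,\dots,\zeta_M)$ has
conditional probability at most $d^{2nM}\prod_jq_{v_j}^{-n}$ in its cell,
outside an event of probability $o(1)$. The expectation of $\psi$ is
therefore $o(1)+O(1/d)$.
\end{proof}

The loss of a power of $d$ is now removed by using many modifications at
once.

\begin{proposition}\label{prop:equi}
Fix $N_0$ and a function $f$ of $z\bmod N_0$. Let $\Phi$ be a
$K(N_0)$-invariant real function on $[G]_\delta$ with $|\Phi|\le1$ and
$\Phi'=0$. Then the expectation of $\Phi(g)f(z)$ under $P_\delta$ is
$o(1)$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:tk} with the exponents $0.4$ and $0.45$, and
fix $\mathbf e$. Make $L:=\lceil d^{0.01}\rceil$ independent choices of
the places $v_j$ and the points $\xi_j$. With probability $1-o(1)$, all
these places are distinct. Let $N$ be the sum of $N_0$ and of $l+1$ times
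each of these places; then $\deg N\le d^{1/2}$.

For $a\le L$, let $\Phi_a$ be the mean value of $\Phi$ after the $a$th
modification, or $0$ if that modification is not defined. This is a
function of $K(N)g$ and of $\zeta=z\bmod N$. Modifications do not change
$f(z)$. So it suffices to show that $L^{-1}\sum_a\Phi_a$ tends to $0$ in
probability under $P_{\delta-\delta(\mathbf e)}$.

Fix $\zeta$ and a shallow $g$. Replace $g$ with $\kappa g$, where
$\kappa$ is uniform in the product of the groups $G'(\cO_v)$ over all the
chosen places. The variable $\Phi_a(\kappa g,\zeta)$ depends only on the
components of $\kappa$ at the $a$th set of places. So these $L$ variables
are independent. By Lemma \ref{lem:hecke}, their means are $o(1)$.

Given $\varepsilon>0$, let $B_\zeta$ be the set of shallow $g$ such that
$|L^{-1}\sum_a\Phi_a(g,\zeta)|>\varepsilon$. By Hoeffding's inequality,
it has measure at most $2\exp(-\varepsilon^2L/8)$ in every
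$G'(\bA)$-orbit. We conclude by Propositions \ref{prop:density} and
\ref{prop:cusp}.
\end{proof}

We may now prove Theorems \ref{thm:count} and \ref{thm:equi}. Let
$\tau\in T(\bA)$ have degree $\beta$, and let $f$ be a function of
$z\bmod N_0$. Let $B$ be the $K(N_0)$-orbit of $\tau$ in $[G]_\beta$.
Since $\tau$ is central, the measure of $B$ does not depend on $\tau$.
Both $\Theta_f$ and $\Theta_f'$ are constant on $B$. Proposition
\ref{prop:equi}, applied to $\Phi=1_B-1_B'$, gives
$\Theta_f(\tau)=\Theta'_f(\tau)+o(q^{-K_X\cdot\beta})$. Together with
Proposition \ref{prop:mean}, this yields
\begin{equation}\label{eqn:main}
\sum_{y\in Y^\circ(F)}f(\tau y)
=q^{-K_X\cdot\beta}\Big(\int_{Y(\bO)}f+o(1)\Big).
\end{equation}

A morphism of class $\beta$ pulls $Y$ back to one of the $h_C^r$ torsors
under $T$ of degree $\beta$ on $C$. If the idele $\tau$ represents that
torsor, and the morphism meets $U$, then it has exactly $(q-1)^r$ lifts
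$y\in Y^\circ(F)$ with $\tau y\in Y(\bO)$. Moreover,
\[
\vol Y(\bO)=q^{(1-g_C)(\dim X+r)}\prod_v
\Big(1-\frac1{q_v}\Big)^r\,\frac{|X(k_v)|}{q_v^{\dim X}} .
\]
So (\ref{eqn:main}) with $f=1$ gives Theorem \ref{thm:count}. Taking for
$f$ the indicator function of a fiber of $Y(\bO)\to X(N)$ gives Theorem
\ref{thm:equi}.

\medskip

Finally, we prove Theorem \ref{thm:manin}. To see that $-K_X$ is big,
consider the map from the distributions of order at most $m$ on $G_0$ to
the sheaf of differential operators of order at most $m$ on $X$. It is
surjective on $U$. It is not surjective along any $D_i$, since the
operators in its image preserve the ideal of $D_i$. So its maximal minors
are sections of a positive multiple of $-K_X$ that vanish on all the
$D_i$. They define an equivariant morphism from $U$ to a projective
space.

The image of a point under this morphism determines the $m$th
infinitesimal neighborhood of the identity in its isotropy group. For
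large $m$, it determines that group itself. So the reduced fibers are
isomorphic to a subgroup of the affine group $N_{G_0}(H_0)/H_0$, and the
morphism is affine over its image. Hence some homogeneous polynomial in
the minors has a non-empty affine non-vanishing locus in $U$. It follows
that $-K_X$ is big.

Next, a curve that meets $U$ may be translated out of any given divisor,
so its class lies in $\Nef(X)$. As $\Theta_1$ is $G(\bO)$-invariant, we
have $\Theta_1(\tau)\ll\Theta_1'(\tau)$ for all $\tau\in T(\bA)$. So the
first assertion of Proposition \ref{prop:mean} gives
$N(\beta)\ll q^{-K_X\cdot\beta}$ for \emph{all} $\beta$.

The number of lattice points of $\Nef(X)$ with $-K_X\cdot\beta=d$ is
asymptotic to $a\,\alpha(X)\,d^{\,r-1}$. All but an arbitrarily small
proportion of them lie in a cone to which Theorem \ref{thm:count}
applies, and the others are controlled by the above bound. This proves
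Theorem \ref{thm:manin}.

\begin{remarks}
(i) The proof gives no error term. It relies on the Frobenius
endomorphism in Section \ref{sec:cusp}, and on the derivations of $F$ in
Sections \ref{sec:conc} and \ref{sec:proofs}. So it does not apply to
number fields. Non-split forms, and non-reductive groups $G_0$, are not
treated here.

\medskip
\noindent
(ii) Disconnected isotropy groups raise a problem of a different nature.
Theorem \ref{thm:equi} implies weak approximation for $U$ over $F$. For
$U=\SL_n/\Gamma$ with $\Gamma$ a finite group, this property would
realize $\Gamma$ as a Galois group over $F$.
\end{remarks}

\end{document}
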